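\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{List Coloring with Independent Colors\\ and Kahn's Basis Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1991, Kahn conjectured that, given an $n\times n$ array of bases of a rank-$n$ matroid, one can pick an element from each entry so that all rows and all columns become bases.
The case of uniform matroids is the Dinitz problem, solved by Galvin, and the case of identical rows is Rota's basis conjecture.
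Buci\'c, Kwan, Pokrovskiy and Sudakov showed how to fill about half of the rows.
This paper proves the conjecture asymptotically: all but $O((n\log n)^{2/3})$ rows can be filled with bases while every column stays independent.
The result follows from an approximate matroid version of the list edge coloring theorem of Borodin, Kostochka and Woodall.
\end{abstract}

\section{Introduction}
Suppose that each edge $e$ of a bipartite graph $G$ has a list $L(e)$ of colors. We wish to color the edges from their lists so that the colors at each vertex are distinct.
Galvin \cite{Galvin} solved the Dinitz problem by showing that lists as long as the maximum degree suffice.
His theorem has the following local form, in which $d(v)$ is the degree of a vertex $v$.

\begin{theorem}[Borodin, Kostochka and Woodall \cite{BKW}]\label{thm:BKW}
If $|L(st)|\geq\max\{d(s),d(t)\}$ for every edge $st$ of a bipartite graph, then the graph has an edge coloring from these lists.
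\end{theorem}

Iwata and Yokoi \cite{IY} carried Galvin's theorem over to supermodular coloring, and Yokoi \cite{Yokoi} did the same for Theorem~\ref{thm:BKW}.
These results replace the stars of $G$ by more general sets, but they still count distinct colors.
The following conjecture, recorded by Huang and Rota \cite{HR} for vector spaces, asks for more: the colors are elements of a matroid, and they have to be independent.\footnote{This differs from asking each color class to be independent in two matroids. That extension of Galvin's theorem was recently disproved by Garami \cite{Garami}.}

\begin{conjecture}[Kahn's basis conjecture]\label{conj:Kahn}
Let $B_{ij}$ $(1\leq i,j\leq n)$ be bases of a matroid of rank $n$.
Then there are elements $b_{ij}\in B_{ij}$ such that every row and every column of the array $(b_{ij})$ is a basis.
\end{conjecture}

For uniform matroids this is the Dinitz problem.
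If $B_{ij}$ depends only on $j$, it is Rota's basis conjecture \cite{HR}: any $n$ bases can be rearranged into $n$ disjoint transversal bases.
Let us say that a set of rows can be \emph{filled} if elements can be chosen in these rows so that each of the rows is a basis and each partial column consists of distinct independent elements.
To our knowledge, the best general result on Conjecture~\ref{conj:Kahn} is the following.

\begin{theorem}[Buci\'c, Kwan, Pokrovskiy and Sudakov \cite{BKPS,BKPS2}]
In Conjecture~\ref{conj:Kahn}, some $(1/2-o(1))n$ rows can be filled.
\end{theorem}

More is known in Rota's special case.
Pokrovskiy \cite{Pok} found $n-o(n)$ disjoint independent partial transversals of size $n-o(n)$, and Montgomery and Sauermann \cite{MS} found $n-o(n)$ disjoint transversal bases.
Arndt et al.\ \cite{AMPSZ} studied algorithms for the related covering problem.
This paper fills $n-o(n)$ rows in Kahn's conjecture, by way of a matroid version of Theorem~\ref{thm:BKW}.

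Let $G=(S,T;E)$ be a simple bipartite graph and $\Sigma$ a finite set of colors.
Suppose that every vertex $v$ carries a matroid $M_v$ on $\Sigma$.
An \emph{independent list coloring} is a choice of $\phi(e)\in L(e)$ for all $e\in E$ such that, at every vertex $v$, the colors of the incident edges are distinct and form an independent set of $M_v$.
We write $\log$ for the natural logarithm.

\begin{theorem}[\bf Main Theorem]\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $G$ have at most $N$ vertices, where $N\geq2$, and let $0<\eps\leq1$.
Suppose that, for each edge $st$ with $s\in S$ and $t\in T$, the list $L(st)$ is independent in both $M_s$ and $M_t$, and
\[
|L(st)|\geq\max\{d(s),\ (1+\eps)d(t),\ C\eps^{-3}\log^2N\}.
\]
Then $G$ has an independent list coloring.
\end{theorem}

No slack is needed on the side of $S$, and for this reason we obtain rows that are whole bases.
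Take $G=K_{m,n}$, with $S$ the set of rows, and put $N=2n$, $\eps=(Cn^{-1}\log^2N)^{1/3}$ and $m=\lfloor n/(1+\eps)\rfloor$.
For large $n$, the theorem applies and gives the following.

\begin{corollary}\label{cor:Kahn}
In Conjecture~\ref{conj:Kahn}, any $n-O((n\log n)^{2/3})$ rows can be filled.
\end{corollary}

With identical rows, we get a new proof of the packing theorem of \cite{MS}, with a power saving in the error term.

\begin{corollary}
Any $n$ bases of a rank-$n$ matroid contain $n-O((n\log n)^{2/3})$ disjoint transversal bases.
\end{corollary}

We color the vertices of $S$ one star at a time.
By Brualdi's exchange theorem \cite{Brualdi}, each new color costs at most one element of every neighboring list.
The task is to spread these losses evenly with respect to exponentially many flats, which we count by Karger's contraction method \cite{Karger} (see also \cite{Quanrud}).
For this we need to round a fractional solution of a matroid intersection problem while controlling exponential moments.
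The rounding of Chekuri, Vondr\'ak and Zenklusen \cite{CVZ} gives such control, and our overall plan is close in spirit to \cite{AMPSZ}. That rounding, however, discards a fraction of the solution and would leave the rows incomplete.
The main part of this paper is a rounding lemma that returns a whole basis.
Its proof shows that, in our setting, a basis that cannot be improved by a short exchange is nearly as good as the fractional solution.

Section~\ref{sec:key} states this key lemma and derives Theorem~\ref{thm:main} from it.
Section~\ref{sec:exchange} describes exchange graphs and lists the properties we need, and Section~\ref{sec:proof} uses them to prove the lemma.
The deferred proofs are collected in Section~\ref{sec:properties}.

\section{Key Lemma}\label{sec:key}
Write $[n]=\{1,\dots,n\}$.
A \emph{system} consists of a finite set $U$, a partition of $U$ into $U_1,\dots,U_n$, and a matroid of rank $n$ on $U$ with rank function $\rk$.
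A \emph{transversal basis} is a basis with one element in each $U_j$.
We put $U_J=\bigcup_{j\in J}U_j$.
For functions $f,w$ on $U$, we put $f(X)=\sum_{u\in X}f(u)$ and $\langle w,f\rangle=\sum_{u\in U}w(u)f(u)$.

A pair $(a,b)\in[n]^2$ is \emph{admissible} if
\[
n-b\leq4a\quad\text{and}\quad n-a\leq4b.
\]
In particular, it is admissible if $a+b\geq n$ or if $a,b\geq n/4$.
A \emph{cut} is a set $U_J\setminus F$, where $J\subseteq[n]$, $F$ is a flat, and $(|J|,n-\rk F)$ is admissible.
A function $w:U\to\R_{\geq0}$ is \emph{ample} if, for all such $J$ and $F$,
\begin{equation}\label{eq:ample}
w(U_J\setminus F)\geq\frac{|J|\,(n-\rk F)}{n}.
\end{equation}

\begin{lemma}[\bf Key Lemma]\label{lem:key}
Let $w$ be ample, let $k\geq1+\log_2n$ be an integer, and let $0<\theta\leq1/(64k)$.
For any finite family of functions $f_i:U\to[0,\theta]$ and numbers $a_i\geq0$, there is a transversal basis $B$ in the support of $w$ such that
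\[
\sum_ia_i\exp(f_i(B))\leq\sum_ia_i\exp\bigl((1+140\sqrt{\theta k})\langle w,f_i\rangle\bigr).
\]
\end{lemma}

We apply the lemma with one function for each cut of each star that is still uncolored.
The next proposition, proved in Section~\ref{sec:properties}, bounds the number of cuts.

\begin{proposition}\label{prop:count}
Let $x:U\to\R_{\geq0}$ satisfy $x(U_j\setminus F)\geq1-\rk F/n$ for every $j$ and every flat $F$.
Then every cut $Q$ has $x(Q)\geq1/5$.
For each $\alpha\geq1/5$, at most $(|U|+1)^{50\alpha}$ cuts satisfy $x(Q)\leq\alpha$.
\end{proposition}

We also need the following exchange property.

\begin{proposition}[Brualdi \cite{Brualdi}]\label{prop:Brualdi}
For bases $B,B'$ of a matroid, there is a bijection $\beta:B\to B'$ such that $B'-\beta(\sigma)+\sigma$ is a basis for every $\sigma\in B$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be large and put $\ell=C\eps^{-3}\log^2N$.
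If $\ell\geq2N$, we can color greedily, since the span of the colors already used at $v$ contains fewer than $d(v)$ elements of any list at $v$.
So assume $\ell<2N$, which implies $1/\eps\leq N$.
We shorten the lists to at most $2N$ colors, keeping the hypothesis, and discard isolated vertices.

\paragraph{The system at a vertex.}
Let $s\in S$ and $n=d(s)$.
The system at $s$ has as elements the pairs $(e,\sigma)$ with $e$ incident to $s$ and $\sigma\in L(e)$, partitioned according to $e$.
A set of pairs is independent if it has at most $n$ members and their colors are distinct and independent in $M_s$.
A transversal basis is then exactly a valid coloring of the star of $s$.

Put $x(e,\sigma)=1/|L(e)|$.
A flat of rank $r<n$ contains at most $r$ pairs belonging to a given edge $e$, and $|L(e)|\geq n$.
Hence $x$ satisfies the hypothesis of Proposition~\ref{prop:count}, and so it is ample.
Here $|U|+1\leq N^3$.
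For $q\geq1$, therefore, at most $N^{30(q+1)}\leq N^{60q}$ cuts have $\lfloor5x(Q)\rfloor=q$.
With $K=2500\,\eps^{-1}\log N$, we get
\begin{equation}\label{eq:initial}
\sum_{Q\text{ cut at }s}\exp(-K\eps x(Q)/8)\leq\sum_{q\geq1}N^{-2q}\leq\frac1N.
\end{equation}

\paragraph{The order of the vertices.}
Give each $s\in S$ an independent uniform label $y_s\in[0,1]$.
For $t\in T$, define
\[
\mu_t=\sum_{s:\,st\in E}\frac1{|L(st)|},\qquad
\mu_t(y)=\sum_{s:\,st\in E,\ y_s<y}\frac1{|L(st)|}.
\]
We have $\mu_t\leq1/(1+\eps)\leq1-\eps/2$ and $\sum_s|L(st)|^{-2}\leq1/\ell$.
By Hoeffding's inequality, for fixed $t$ and $y$, the probability that $|\mu_t(y)-y\mu_t|>\eps/32$ is at most $2\exp(-\eps^2\ell/512)$.
Take a union bound over $t$ and over a grid of $O(N)$ values of $y$ with spacing at most $\eps/32$.
Since $\mu_t(y)$ is monotone, we can fix distinct labels such that
\begin{equation}\label{eq:order}
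|\mu_t(y)-y\mu_t|\leq\eps/16\qquad(t\in T,\ 0\leq y\leq1).
\end{equation}
Let $\delta_s=\eps/(32\sqrt{y_s+\eps})$.
As $\mu_t(y)\leq y+\eps$, integration by parts gives
\begin{equation}\label{eq:delta}
\sum_{s:\,st\in E}\frac{\delta_s}{|L(st)|}
=\frac\eps{32}\left(\frac{\mu_t}{\sqrt{1+\eps}}+\int_0^1\frac{\mu_t(y)\,dy}{2(y+\eps)^{3/2}}\right)\leq\frac\eps{16}.
\end{equation}

We process the vertices of $S$ in decreasing order of their labels.
Each $t\in T$ holds a number $p_t$, which starts at $1-\eps/8$ and is decreased by $(1+\delta_s)/|L(st)|$ when a neighbor $s$ is processed.
By \eqref{eq:order} and \eqref{eq:delta}, just after $s$ is processed,
\begin{equation}\label{eq:p}
p_t\geq1-\frac\eps8-(1-y_s)\Bigl(1-\frac\eps2\Bigr)-\frac\eps{16}-\frac\eps{16}\geq\frac{y_s+\eps}4.
\end{equation}

\paragraph{The invariants.}
Let $\Sigma_t$ be the set of colors used so far at $t\in T$.
Each uncolored edge $e=st$ has a current list $L'(e)\subseteq L(e)$, which is initially $L(e)$.
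Define $w(e,\sigma)=x(e,\sigma)/p_t$ if $\sigma\in L'(e)$, and $w(e,\sigma)=0$ otherwise.
We maintain the following conditions.
\begin{enumerate}
\item[(i)] For each uncolored edge $e=st$, the list $L'(e)$ is an independent set of the contraction $M_t/\Sigma_t$.
\item[(ii)] $\Phi:=\sum_Q\exp\bigl(K(x(Q)-w(Q))\bigr)\leq1$, where $Q$ runs over the cuts at all unprocessed vertices of $S$.
\end{enumerate}
At the start $w\geq(1+\eps/8)x$, so (ii) follows from \eqref{eq:initial}.
Condition (ii) implies $w(Q)\geq x(Q)$ for every such cut. Thus $w$ is ample in the system at every unprocessed vertex.

\paragraph{Processing a vertex $s$.}
Consider an edge $e=st$ and another uncolored edge $e'=s't$.
Extend $L'(e)$ and $L'(e')$ to bases of $M_t/\Sigma_t$, and let $\beta_{e'}$ be the bijection of Proposition~\ref{prop:Brualdi} from the first basis to the second.
If $e$ receives a color $\sigma\in L'(e)$, we delete $\beta_{e'}(\sigma)$ from $L'(e')$, if it is there.
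Then the colors at $t$ remain distinct and independent, and (i) is preserved.
It remains to choose the colors so as to preserve (ii).

Let $\tilde w$ denote the weights computed with the new values of $p_t$, but before these deletions.
For a pair $u'$ belonging to $e'=s't$ as above, the rule for updating $p_t$ gives
\begin{equation}\label{eq:rescale}
\tilde w(u')-w(u')=\frac{1+\delta_s}{p_t|L(st)|}\,\tilde w(u'),
\end{equation}
where $p_t$ is the old value. The weights of the other pairs outside the system at $s$ do not change.

Let $Q$ be a cut at an unprocessed vertex $s'\neq s$.
We define a function $f_Q$ on the system at $s$ as follows.
Suppose that $\sigma\in L'(st)$, that $e'=s't$ is an edge, and that $u'=(e',\beta_{e'}(\sigma))$ lies in $Q$. Then $f_Q(st,\sigma)=K\tilde w(u')$.
In all other cases $f_Q$ is zero.
If the star of $s$ is colored by a transversal basis $B$ in the support of $w$, then the new potential is
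\[
\sum_Qa_Q\exp(f_Q(B)),\qquad\text{where } a_Q=\exp\bigl(K(x(Q)-\tilde w(Q))\bigr).
\]
Since each $\beta_{e'}$ is injective, \eqref{eq:rescale} implies
\begin{equation}\label{eq:mean}
(1+\delta_s)\langle w,f_Q\rangle\leq K(\tilde w(Q)-w(Q)).
\end{equation}
By \eqref{eq:p}, every $f_Q$ is bounded by $\theta=4K/((y_s+\eps)\ell)$.
For $k=1+\lceil\log_2N\rceil$, we have $\theta k=O(\eps^2/(C(y_s+\eps)))$.
As $C$ is large, this gives $\theta k\leq1/64$ and $140\sqrt{\theta k}\leq\delta_s$.
Lemma~\ref{lem:key} and \eqref{eq:mean} now provide a basis $B$ for which the new potential is at most
\[
\sum_Qa_Q\exp\bigl(K(\tilde w(Q)-w(Q))\bigr)\leq\Phi.
\]
Hence (ii) is preserved. When all of $S$ has been processed, we have an independent list coloring.
\end{proof}

\section{Exchange Graphs}\label{sec:exchange}
In this section and the next, we fix a system, an ample function $w$, and an integer $k\geq1+\log_2n$.
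Transversal bases are always taken inside the support of $w$.

\begin{claim}\label{claim:Rado}
A transversal basis exists.
\end{claim}
\begin{proof}
By Rado's theorem \cite{Rado}, it is enough that the elements of positive weight in $U_J$ have rank at least $|J|$, for every $J$.
Suppose that they span a flat $F$ with $\rk F<|J|$.
Then $(|J|,n-\rk F)$ is admissible and $w(U_J\setminus F)=0$, contrary to \eqref{eq:ample}.
\end{proof}

Let $B=\{b_1,\dots,b_n\}$ be a transversal basis with $b_j\in U_j$.
For an element $u\in U_j$ of positive weight, we call $j$ the \emph{tail} of $u$. We call $h\in[n]$ a \emph{head} of $u$ if $B-b_h+u$ is a basis.
The \emph{exchange graph} of $B$ is the directed multigraph on $[n]$ in which each such $u$ gives an arc from its tail to each of its heads. Loops are allowed.

For $J,A\subseteq[n]$, let $w(J,A)$ be the total weight of the elements that have their tail in $J$ and at least one head in $A$.
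An element has a head in $A$ exactly when it is not spanned by $\{b_h:h\notin A\}$.
Therefore \eqref{eq:ample} gives
\begin{equation}\label{eq:expand}
w(J,A)\geq|J||A|/n\qquad\text{whenever }(|J|,|A|)\text{ is admissible}.
\end{equation}

Now let $c:U\to\R_{\geq0}$.
An arc given by $u\in U_j$ has \emph{cost} $c(u)$ and \emph{length} $c(u)-c(b_j)$.
Costs and lengths add along walks, and the length of a walk never exceeds its cost.
For a positive integer $V$, we call $B$ \emph{$V$-optimal} for $c$ if $c(B')\geq c(B)$ for every transversal basis $B'$ with $|B'\setminus B|\leq V$.

We need two properties of exchange graphs, both proved in Section~\ref{sec:properties}.
The first is a standard fact from weighted matroid intersection (cf.\ \cite[Chapter~41]{Schrijver}).

\begin{proposition}\label{prop:cycle}
If $B$ is $V$-optimal for $c$, then no closed walk with at most $V$ arcs has negative length.
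\end{proposition}

The second turns the expansion \eqref{eq:expand} into short and cheap walks, in the spirit of Leighton and Rao \cite{LR}.

\begin{proposition}\label{prop:hub}
There is a vertex $z\in[n]$ with the following property.
For each $j\in[n]$, one can choose a walk from $z$ to $j$ and a walk from $j$ to $z$, each with at most $2k$ arcs, so that these $2n$ walks have total cost at most $37k\langle w,c\rangle$.
\end{proposition}

\section{Proof of the Key Lemma}\label{sec:proof}
We first treat linear costs.

\begin{lemma}\label{lem:local}
Let $c:U\to\R_{\geq0}$ and $V\geq8k$.
If a transversal basis $B$ is $V$-optimal for $c$, then $c(B)\leq(1+74k/V)\langle w,c\rangle$.
\end{lemma}
\begin{proof}
Put $W=\langle w,c\rangle$, and take $z$ and the walks of Proposition~\ref{prop:hub}.
For $i\geq2k$, let $D_i(j)$ be the least length of a walk from $j$ to $z$ with at most $i$ arcs. It is nonincreasing in $i$.
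The value $D_{2k}(j)$ is at most the cost of the chosen walk from $j$ to $z$.
By Proposition~\ref{prop:cycle}, $-D_{V-2k}(j)$ is at most the cost of the chosen walk from $z$ to $j$.
Hence $\sum_j(D_{2k}(j)-D_{V-2k}(j))\leq37kW$, and some $i$ with $2k\leq i<V-2k$ satisfies
\begin{equation}\label{eq:gamma}
\gamma:=\sum_j\bigl(D_i(j)-D_{i+1}(j)\bigr)\leq\frac{37kW}{V-4k}\leq\frac{74kW}V.
\end{equation}

Let $\alpha_j=D_{i+1}(j)+c(b_j)$.
If $u$ has tail $j$ and head $h$, then $D_{i+1}(j)\leq c(u)-c(b_j)+D_i(h)$, that is,
\begin{equation}\label{eq:dual}
\alpha_j-D_i(h)\leq c(u).
\end{equation}
For $r\in\R$, let $J_r=\{j:\alpha_j>r\}$ and $A_r=\{h:D_i(h)\leq r\}$.
An element $u$ with tail $j$ is counted in $w(J_r,A_r)$ only if $\min_hD_i(h)\leq r<\alpha_j$, where $h$ ranges over its heads.
By \eqref{eq:dual}, these values of $r$ form a set of measure at most $c(u)$.
It follows that $\int w(J_r,A_r)\,dr\leq W$.

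On the other hand, $w(J_r,A_r)\geq|J_r|+|A_r|-n$.
This is trivial if the right side is not positive. Otherwise it follows from \eqref{eq:expand}, because $ab/n\geq a+b-n$ for $a,b\leq n$.
Consequently,
\[
W\geq\int\bigl(|J_r|-(n-|A_r|)\bigr)\,dr=\sum_j\bigl(\alpha_j-D_i(j)\bigr)=c(B)-\gamma,
\]
and \eqref{eq:gamma} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
By Claim~\ref{claim:Rado}, we can choose a transversal basis $B$ minimizing $\Psi(B)=\sum_ia_i\exp(f_i(B))$.
Put
\[
V=\bigl\lceil\sqrt{k/\theta}\,\bigr\rceil,\qquad\eta=\theta V,\qquad c=\sum_ia_i\exp(f_i(B))\,f_i.
\]
Then $V\geq8k$ and $\eta\leq2\sqrt{\theta k}\leq1/4$.

Let $B'$ be a transversal basis with $|B'\setminus B|\leq V$.
The numbers $f_i^+=f_i(B'\setminus B)$ and $f_i^-=f_i(B\setminus B')$ lie in $[0,\eta]$.
Using $e^y-1\leq y+y^2$ for $|y|\leq1$, we obtain
\[
\exp(f_i^+-f_i^-)-1\leq(1+\eta)f_i^+-(1-\eta)f_i^-.
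\]
Multiplying by $a_i\exp(f_i(B))$ and summing gives
\[
0\leq\Psi(B')-\Psi(B)\leq(1+\eta)\,c(B'\setminus B)-(1-\eta)\,c(B\setminus B').
\]
Thus $B$ is $V$-optimal for the cost that equals $(1-\eta)c$ on $B$ and $(1+\eta)c$ elsewhere.
With $\delta=140\sqrt{\theta k}$, Lemma~\ref{lem:local} yields
\begin{equation}\label{eq:gradient}
c(B)\leq\frac{1+\eta}{1-\eta}\Bigl(1+\frac{74k}V\Bigr)\langle w,c\rangle
\leq(1+6\sqrt{\theta k})(1+74\sqrt{\theta k})\langle w,c\rangle\leq(1+\delta)\langle w,c\rangle.
\end{equation}
Finally, convexity of the exponential function gives
\begin{align*}
\sum_ia_i\exp\bigl((1+\delta)\langle w,f_i\rangle\bigr)
&\geq\sum_ia_i\exp(f_i(B))\bigl(1+(1+\delta)\langle w,f_i\rangle-f_i(B)\bigr)\\
&=\Psi(B)+(1+\delta)\langle w,c\rangle-c(B),
\end{align*}
which is at least $\Psi(B)$ by \eqref{eq:gradient}.
\end{proof}

\section{Properties of Exchange Graphs and Cuts}\label{sec:properties}
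We now prove Propositions~\ref{prop:cycle}, \ref{prop:hub} and \ref{prop:count}, in this order.

\subsection{Short Cycles}
We use the unique matching lemma (see \cite[Chapter~39]{Schrijver}).
Let $B$ be a basis and $|B'|=|B|$, and join $u\in B'\setminus B$ to $b\in B\setminus B'$ whenever $B-b+u$ is a basis.
The lemma states that, if this bipartite graph has exactly one perfect matching, then $B'$ is a basis.

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
A closed walk decomposes into cycles. So suppose that some cycle with at most $V$ arcs has length $\lambda<0$, and choose one with the fewest arcs.
View it as a cyclic permutation $\pi$ of its vertex set $Z$, and let $u_j$ be the element giving its arc out of $j\in Z$.
We have $u_j\neq b_j$, since $b_j$ gives only a loop of length zero.
Let $B'$ arise from $B$ by replacing $b_j$ with $u_j$ for all $j\in Z$.
Then $c(B')-c(B)=\lambda<0$, so $B'$ is not a basis by $V$-optimality.

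By the unique matching lemma, there is a permutation $\pi'\neq\pi$ of $Z$ such that $\pi'(j)$ is a head of $u_j$ for each $j$.
An arc of $\pi'$ that is not in $\pi$, together with a path in $\pi$, forms a cycle with fewer than $|Z|$ arcs.
Extend this cycle to a decomposition into cycles of the $2|Z|$ arcs of $\pi$ and $\pi'$, counted with multiplicity.
Their total length is $2\lambda$.
At most one of them has $|Z|$ arcs, and such a cycle has length $\lambda$.
Hence some cycle with fewer than $|Z|$ arcs has negative length, a contradiction.
\end{proof}

\subsection{Cheap Walks}
Put $W=\langle w,c\rangle$, and call an arc \emph{cheap} if its cost is at most $17W/n$.

\begin{claim}\label{claim:center}
There are $z\in[n]$ and sets $R^+,R^-\subseteq[n]$, each of size greater than $3n/4$, such that $z$ reaches every vertex of $R^+$, and every vertex of $R^-$ reaches $z$, by a walk of $k$ cheap arcs.
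\end{claim}
\begin{proof}
The elements with $c(u)>17W/n$ have total weight at most $n/17$.
If $|J|,|A|\geq n/4$, then $w(J,A)\geq n/16$ by \eqref{eq:expand}, so there is a cheap arc from $J$ to $A$.
Let $\Gamma^i(X)$ be the set of vertices reached from $X$ by a walk of exactly $i$ cheap arcs.
We have shown that $|X|\geq n/4$ implies $|\Gamma^1(X)|>3n/4$.

If $|\Gamma^i(X)|>3n/4$ and we split $X$ as evenly as possible into two parts, then one part $X'$ has $|\Gamma^i(X')|>3n/8$. Hence $|\Gamma^{i+1}(X')|>3n/4$.
After $k-1\geq\log_2n$ such splittings, one vertex is left.
Thus every set of at least $n/4$ vertices contains a vertex $z$ with $|\Gamma^k(\{z\})|>3n/4$, and so fewer than $n/4$ vertices lack this property.
The same holds with all arcs reversed. Some vertex therefore has both properties.
\end{proof}

\begin{claim}\label{claim:distance}
Let $R\subseteq[n]$ with $|R|>3n/4$, and let $g_i(j)$ be the least cost of a walk with at most $i$ arcs from $R$ to $j$, or $\infty$ if there is none.
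Then $\sum_jg_k(j)\leq4kW/3$.
The same bound holds for walks from $j$ to $R$.
\end{claim}
\begin{proof}
For $r\geq0$, let $X_i=\{j:g_i(j)>r\}$ and $Y_i=[n]\setminus X_i$.
Then $X_0\supseteq X_1\supseteq\cdots$ and $|X_0|<n/4$.
If $X_k\neq\emptyset$, then $4^k>n$ implies that $|X_{i+1}|\geq|X_i|/4$ for some $i<k$.
For this $i$, the pair $(|Y_i|,|X_{i+1}|)$ is admissible, and \eqref{eq:expand} gives $w(Y_i,X_{i+1})\geq3|X_k|/4$.
In all cases, therefore,
\[
|X_k|\leq\frac43\sum_{i<k}w(Y_i,X_{i+1}).
\]
An element $u$ with tail $j$ is counted in $w(Y_i,X_{i+1})$ only if it has a head $h$ with
\[
g_i(j)\leq r<g_{i+1}(h)\leq g_i(j)+c(u).
\]
Hence $\int_0^\infty w(Y_i,X_{i+1})\,dr\leq W$ for each $i$.
Since $\int_0^\infty|X_k|\,dr=\sum_jg_k(j)$, the first bound follows.

For walks to $R$, define $g_i$, $X_i$ and $Y_i$ accordingly and use $w(X_{i+1},Y_i)$ instead.
Admissibility is symmetric, so the first part of the argument is unchanged.
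An element $u$ with tail $j$ is now counted only if
\[
\min_hg_i(h)\leq r<g_{i+1}(j)\leq\min_hg_i(h)+c(u),
\]
where $h$ ranges over its heads. The integration is the same.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hub}]
Take $z$, $R^+$ and $R^-$ from Claim~\ref{claim:center}.
To go from $z$ to $j$, follow $k$ cheap arcs to a suitable vertex of $R^+$, and then follow the walk given by Claim~\ref{claim:distance}.
These $n$ walks have total cost at most $17kW+4kW/3$.
The walks to $z$ are formed through $R^-$ in the same way, and the overall cost is at most $37kW$.
\end{proof}

\subsection{Counting Cuts}
\begin{proof}[Proof of Proposition~\ref{prop:count}]
Let $Q=U_J\setminus F$ be a cut, and put $a=|J|$ and $b=n-\rk F$.
Admissibility gives $\max\{a,b\}\geq n/5$. Hence
\[
x(Q)\geq ab/n\geq\min\{a,b\}/5\geq1/5.
\]
Now suppose that $x(Q)\leq\alpha$, and write $P=|U|+1$. Note that $P>n$.

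If $a\leq b$, then $a\leq5\alpha$ and $\rk F\leq4a\leq20\alpha$.
The cut is determined by $J$ and a basis of $F$, so there are at most $P^{25\alpha}$ cuts of this kind.

If $b\leq a$, then $a\geq n/5$ and $n-a\leq4b\leq20\alpha$.
There are at most $P^{20\alpha}$ choices for $J$. Fix one, and let $q=\lceil10\alpha\rceil\leq15\alpha$.
We build a random chain of flats, starting from the flat $F_0$ of rank zero.
As long as $n-i>q$, choose $u\in U_J\setminus F_i$ with probability proportional to $x(u)$, and let $F_{i+1}$ be the span of $F_i+u$.
We have $x(U_J\setminus F_i)\geq a(n-i)/n\geq(n-i)/5$.

Let $F$ be any flat with $x(U_J\setminus F)\leq\alpha$.
If $F_i\subseteq F$, then $F_{i+1}\not\subseteq F$ with probability at most $5\alpha/(n-i)\leq1/2$.
So the last flat of the chain lies in $F$ with probability at least
\[
\prod_{q<m\leq n}\Bigl(1-\frac{5\alpha}m\Bigr)\geq\exp\Bigl(-10\alpha\sum_{m=2}^n\frac1m\Bigr)\geq n^{-10\alpha}.
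\]
The last flat has rank at least $n-q$, so it lies in at most $P^q$ flats.
It follows that there are at most $n^{10\alpha}P^q\leq P^{25\alpha}$ choices for $F$.

Altogether, the number of cuts is at most $P^{25\alpha}+P^{45\alpha}\leq P^{50\alpha}$.
\end{proof}

\begin{remark}
Conjecture~\ref{conj:Kahn} itself is not settled here, since Corollary~\ref{cor:Kahn} leaves $O((n\log n)^{2/3})$ rows unfilled.
The exponent $2/3$ comes from balancing three losses: the initial decrease of $p_t$, the second-order term $\theta V$, and the error $k/V$ in Lemma~\ref{lem:local}.
It is natural to ask whether Theorem~\ref{thm:main} holds under the exact condition $|L(st)|\geq\max\{d(s),d(t)\}$ of Theorem~\ref{thm:BKW}.
A positive answer would prove the conjectures of both Kahn and Rota.
\end{remark}

\end{document}
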